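\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{The mean-field threshold for percolation on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the transitive graphs of large degree $d$ on which the giant component of bond percolation appears at $p=1/d$ and has the Erd\H os--R\'enyi size. Among graphs on $n$ vertices whose diameter is smaller than $n/d$ by a power of $\log(n/d)$, this happens if and only if every set of between $d/2$ and $n/2$ vertices has edge boundary much larger than $d$. Nothing is assumed about girth or spectral gap.

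For infinite unimodular transitive graphs of superlinear growth, the same condition is equivalent to $p_c\sim1/d$, and $p_c\le C/d$ always holds with a universal $C$. This proves a conjecture of Easo and Hutchcroft for all unimodular graphs, and so for all Cayley graphs. At bounded degree we obtain the Alon--Benjamini--Stacey conjecture, that the giant is unique at every $p$, up to the power of the logarithm in its hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Keep each edge of a graph $G$ independently with probability $p$. Write $\C(x)$ for the cluster of a vertex $x$, and $\C_1,\C_2$ for the two largest clusters. Let $\zeta(\lambda)$ be the survival probability of a branching process with Poisson($\lambda$) offspring. On the complete graph $K_n$ with $p=\lambda/n$, Erd\H os and R\'enyi \cite{ER} showed that $|\C_1|/n\to\zeta(\lambda)$.

On any graph of large degree $d$, a cluster at $p=\lambda/d$ starts out like the same branching process. The mean-field prediction is that this local picture decides the global one. Nachmias \cite{N} confirmed it, down to the scaling window, for transitive graphs on which the non-backtracking walk rarely returns. The prediction can also fail. Two copies of $K_n$ joined by a perfect matching have two giants with positive probability, and a very long graph may have none. We show that, for the location of the threshold and the size of the giant, these are essentially the only obstructions.

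\subsection{Finite graphs of large degree}
All graphs are simple, connected and locally finite. We write $n\le\infty$ for the number of vertices and $\partial S$ for the edge boundary of $S$, and we set
$$\Gamma(G)=\inf\big\{|\partial S|/d\ :\ S\text{ finite},\ d/2\le|S|\le n/2\big\}.$$

\begin{theorem}\label{finite}
There is a universal constant $q$ with the following property. Let $G_n$ be transitive graphs with $n$ vertices and degree $d=d(n)\to\infty$, such that
\begin{equation}\label{diam}
\diam(G_n)=O\Big(\frac{n/d}{\log^q(2n/d)}\Big).
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma(G_n)\to\infty$.
\item[(ii)] For every $\lambda>1$, at $p=\lambda/d$ we have $|\C_1|/n\to\zeta(\lambda)$ in probability.
\end{enumerate}
When they hold, also $|\C_2|/n\to0$ in probability.
\end{theorem}

Every $d$-regular graph has diameter $O(n/d)$, so \eqref{diam} excludes only graphs that are almost as long as possible. Given \eqref{diam}, condition (i) holds for all edge-transitive graphs, by Lemma \ref{cond}. The proof of Lemma \ref{blocks} shows that it fails only when the graph splits into blocks of $O(d)$ vertices, with $O(1)$ edges leaving the block at each vertex.

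\subsection{Infinite graphs}
A transitive graph is \emph{unimodular} if it obeys the mass-transport principle \cite[Chapter 8]{LP}. Finite transitive graphs and Cayley graphs are unimodular. If the volume growth is linear, then $p_c=1$.

\begin{theorem}\label{infinite}
Consider infinite unimodular transitive graphs of superlinear growth.
\begin{enumerate}
\item[(a)] There is a universal constant $C$ such that every such graph has $p_c\le C/d$.
\item[(b)] Along a sequence of such graphs with $d\to\infty$, we have $dp_c\to1$ if and only if $\Gamma\to\infty$. In that case $\pr_{\lambda/d}(|\C(x)|=\infty)\to\zeta(\lambda)$ for every $\lambda>1$.
\end{enumerate}
\end{theorem}

Easo and Hutchcroft \cite{EH2} conjectured (a) for all transitive graphs of superlinear growth.

\subsection{Bounded degree}
Alon, Benjamini and Stacey \cite{ABS} conjectured that on transitive graphs of bounded degree and diameter $o(n/\log n)$, two giants are unlikely at every $p$, including the critical one.

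\begin{theorem}\label{abs}
Let $G_n$ be transitive graphs with $n$ vertices, bounded degree and diameter $O(n/\log^qn)$. Then for every $a>0$,
$$\sup_p\pr_p(|\C_2|\ge an)\to0 .$$
If $G_n$ converges locally to $G$ and $p_n\to p$, then $|\C_1|/n$ converges in probability to the density of infinite clusters in $G$ at $p$.
\end{theorem}

\subsection{A finite-size criterion}\label{crit}
All three theorems come from one criterion, whose constants do not depend on the degree. Put $\ell=\log_2(2n/d)$. Call a transitive graph \emph{$\alpha$-admissible} if it is finite with diameter at most $\alpha(n/d)\ell^{-q}$, or if it is infinite, unimodular and of superlinear growth.

We allow automorphism-invariant edge weights $J$ with
\begin{equation}\label{weights}
J_e\ge1/d,\qquad\sum_{e\ni x}J_e\le2 .
\end{equation}
Each edge opens at an independent exponential time of rate $J_e$, so at time $\beta$ it is open with probability $p_e=1-e^{-\beta J_e}$. All times lie in a fixed interval $[0,\beta_*]$. Write $\C(A)$ for the union of the clusters meeting $A$, and
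$$\capa(A)=\inf\{J(\partial S):A\subset S,\ S\text{ finite},\ |S|\le n/2\}.$$
Fix a root $o$. Let $\theta(\beta)$ denote $\E_\beta|\C_1|/n$ if $G$ is finite, and $\pr_\beta(|\C(o)|=\infty)$ otherwise.

\begin{theorem}\label{criterion}
Given $\alpha,\beta_*,h_0$ and $\eps\in(0,1)$, for every sufficiently large $j_0$ there is $M_0$ such that the following holds. Let $G$ be $\alpha$-admissible with $n/d\ge M_0$, and let $\beta_0\le\beta_*-\eps$. Suppose that for all $h\in[h_0,\sqrt{n/d}\,]$ and all finite $A$ with $\capa(A)\ge h$,
\begin{equation}\label{base}
\pr_{\beta_0}\Big(|\C(A)|<d\max\{\sqrt h,2^{j_0}\}\Big)\le\exp(-h^{1/20}).
\end{equation}
Then $\theta(\beta_0+\eps)\ge\pr_{\beta_0}(|\C(o)|\ge2^{j_0}d)-\eps$.
\end{theorem}

\subsection{Related results}
The mean-field threshold was known for many particular families. These include the hypercube \cite{AKS}, the lattice $\mathbb Z^k$ as $k\to\infty$ \cite{Ke}, spread-out graphs of polynomial growth \cite{Pe,ST}, pseudo-random graphs \cite{FKM}, dense graphs \cite{BBCR} and high-dimensional products \cite{DEKK}. For arbitrary finite graphs, Christoph, Morawski and Wigderson \cite{CMW} locate the appearance of clusters whose size is comparable to the spectral radius, which here equals $d$. Our task is to pass from size $d$ to size $n$.

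Superlinear growth implies $p_c<1$ \cite{DGRSY}; see \cite{HT} for finite graphs and \cite{PS} for a uniform gap. Local-to-global theorems at bounded degree are due to Easo and Hutchcroft \cite{EH2} for infinite graphs, and to Easo \cite{E} for finite graphs that do not converge rapidly to a circle. Uniqueness of the giant in the strictly supercritical regime is proved in \cite{EH1}. Away from circles, Theorem \ref{abs} can be deduced from these works and \cite{OAI}. Its new content is the case of long, thin graphs.

Theorem \ref{abs} uses the recent theorems of \cite{DERST} and \cite{OAI}. Theorems \ref{finite}, \ref{infinite} and \ref{criterion} do not, and they use no structure theory of groups.

\subsection{Proof idea}
We raise $\beta$ slowly and follow one cluster, in the spirit of the sprinkling of \cite{AKS}. Suppose that it currently equals $\Sigma$. It grows quickly if many boundary edges of $\Sigma$ lead to large clusters of $G\setminus\Sigma$. The difficulty is that $\Sigma$ could be surrounded by a layer of small clusters.

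To exclude this, we give each vertex a small region whose resampling has a fair chance of putting the vertex in a large cluster. That cluster is either large without the help of $\Sigma$, or attached to $\Sigma$. Along a path leading away from $\Sigma$ the second type gives way to the first, and Harris' inequality produces pivotal edges where this happens. A flow out of $\Sigma$ supplies many such paths. The resulting growth estimate then provides regions for the next scale.

Counting the contacts of a fixed set with the large clusters of its complement, and looking for places where the type of connection changes, are ideas taken from Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{DERST}. The resampling, and the use of exit probabilities to obtain connections at polynomial cost, adapt arguments of Cerf \cite{Ce}. Independence of the degree comes from two further devices: a sparse conductance that carries the flow, and regions built from blocks adapted to the small cuts of $G$.

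\subsection{Organization}
Section \ref{appl} derives Theorem \ref{abs} from Theorem \ref{criterion} and proves that the cut condition is necessary. Section \ref{pre} contains the geometric lemmas and Section \ref{lower} the probabilistic ones. Section \ref{proofs} proves Theorem \ref{criterion} and completes Theorems \ref{finite} and \ref{infinite}. Section \ref{conc} lists what remains open.

\section{Bounded degree, and necessity of the cut condition}\label{appl}

Call a vertex \emph{$s$-large} if its cluster has at least $s$ vertices, and let $Z_s$ be the number of such vertices. Changing one edge changes $Z_s$ by at most $2s$. So the Efron--Stein inequality gives $\operatorname{Var}Z_s=O(s^2n)$ when $pd$ is bounded. Since $|\C_1|+|\C_2|\le Z_s+2s$, we obtain the following.

\begin{lemma}\label{mean}
Consider finite transitive graphs with $n\to\infty$ and $pd$ bounded. If
$$\lim_{s\to\infty}\limsup_n\pr(|\C(o)|\ge s)\le z\le\liminf_n\E|\C_1|/n,$$
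then $|\C_1|/n\to z$ and $|\C_2|/n\to0$ in probability.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{abs}.}
Passing to subsequences, assume that $G_n\to G$ locally and $p_n\to p$. The limit is transitive and unimodular. It has superlinear growth by \eqref{growth} below, so Lemma \ref{cond} gives $|\partial S|\ge c|S|^{1/6}$ for finite $S\subset G$. Let $\theta_G$ be its infinite cluster density. We use three known results.
\begin{itemize}
\item $p_c(G)<1$ \cite{DGRSY}, and hence $\theta_G(p_c)=0$ \cite[Theorem 1.1]{OAI}.
\item $\theta_G$ is continuous on $(p_c,1]$ \cite{Sch}.
\item For $p'>p_c$ we have $\pr_{p'}(s\le|\C(o)|<\infty)\le e^{-c\Psi(s)}$, where $\Psi(s)$ is the least edge boundary of a finite set of size at least $s$ \cite{DERST}.
\end{itemize}
The first inequality of Lemma \ref{mean} holds with $z=\theta_G(p)$, by local convergence. If $p\le p_c$, then $z=0$ and we are done. Otherwise fix $p'\in(p_c,p)$, take $J\equiv1/d$, and let $\beta_0$ correspond to $p'$. We verify \eqref{base} for large $n$.

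A set with $\capa(A)\ge h$ has at least $h$ vertices. So only a bounded range of $h$, depending on $j_0$, needs attention, and we may replace $A$ by a subset of size $\lceil h\rceil$. Put $s=\lfloor h^{1/3}\rfloor$ and $\vartheta=\theta_G(p')/2$.

For each $s$-large $x$, let $T_x$ be a uniformly chosen set of $s$ vertices that contains $x$ and is connected by open edges. By mass transport, $\sum_x\pr(y\in T_x)\le s$ for every $y$. Now sample uniform points of $A$ one at a time and reveal their clusters, until an $s$-large one appears. If the revealed set is $U$, the next point succeeds with probability at least $\vartheta-s|U|/|A|$, because any $T_x$ avoiding $U$ is still available. The first $\lfloor\vartheta|A|/2s^2\rfloor$ trials therefore each succeed with probability at least $\vartheta/2$. Hence $A$ has no $s$-large vertex with probability at most $Ce^{-ch^{1/3}}$.

By local convergence, the probability that some vertex of $A$ has a cluster of size between $s$ and $d\max\{\sqrt h,2^{j_0}\}$ is at most $2|A|e^{-cs^{1/6}}$. This gives \eqref{base}, with $h_0$ independent of $j_0$. Theorem \ref{criterion}, applied with small $\eps$, yields $\liminf\E_{p_n}|\C_1|/n\ge\theta_G(p')$. Let $p'\uparrow p$ and apply Lemma \ref{mean}. \qed

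\medskip
For $p=\lambda/d$, fixed $s$ and $d\to\infty$, the probability $\pr(|\C(o)|\ge s)$ converges to the corresponding probability for the Poisson branching process. Thus
\begin{equation}\label{gw}
\lim_{s\to\infty}\lim_{d\to\infty}\pr_{\lambda/d}(|\C(o)|\ge s)=\zeta(\lambda).
\end{equation}

\noindent{\bf Necessity in Theorems \ref{finite} and \ref{infinite}(b).}
Suppose that along a subsequence there are finite sets $S$ with $d/2\le|S|\le n/2$ and $|\partial S|\le Kd$, where $K$ is fixed.

For infinite graphs we use the criterion of \cite{DT}: we have $p\le p_c$ whenever
$$p\sum_{xy\in\partial S,\,x\in S}\pr_p(u\leftrightarrow x\text{ in }S)<1\quad\text{for some }u\in S.$$
At $p=\lambda/d$, the average of the left side over $u\in S$ is at most $\lambda K(\pr(|\C(o)|\ge s)+s/|S|)$. By \eqref{gw}, this is eventually below $1$ for some fixed $\lambda>1$. So $dp_c$ does not tend to $1$.

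For finite graphs, assume (ii) and fix $\lambda>1$. By \eqref{gw} and transitivity, the probability that a given vertex is $s$-large but outside $\C_1$ tends to $0$, as $n\to\infty$ and then $s\to\infty$. Closing $\partial S$ destroys on average at most $2s\lambda K=o(|S|)$ of the $s$-large vertices. So for large $n$ there are $u\in S$ and $v\notin S$, each of which is $s$-large within its own side with probability at least $\zeta(\lambda)/2$. The set $\partial S$ is closed with probability at least $e^{-2\lambda K}$, independently of the two sides. Thus, with probability bounded below uniformly in $s$, the vertices $u$ and $v$ are $s$-large and in different clusters. This is a contradiction. \qed

\section{Preliminaries}\label{pre}

From now on $G$ is $\alpha$-admissible and $J$ satisfies \eqref{weights}. Constants $c,C,h_1$ may depend on $\alpha,\beta_*,\eps$, but exponents are universal. Let $\Gr(r)$ be the volume of a ball of radius $r$.

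\subsection{A sparse conductance}
The next lemma combines a packing argument like that of \cite{BFT} with the Coulhon--Saloff-Coste inequality \cite{CS}.

\begin{lemma}\label{cond}
There are invariant edge weights $w\ge0$ with $\sum_{e\ni x}w_e\le1/d$, and in particular $w\le J$, such that every finite $S$ with $d/2\le|S|\le n/2$ has
\begin{equation}\label{iso}
w(\partial S)\ge c_0\min\{(|S|/d)^{1/6},\ \ell^{q-2}\}.
\end{equation}
The constant $c_0>0$ depends only on $\alpha$, and is universal for infinite graphs.
\end{lemma}

\noindent{\bf Proof.}
Let $D$ be the diameter and $L=n/(dD)$, with $L=\infty$ for infinite graphs. We first show that, with a universal $c$,
\begin{equation}\label{growth}
\Gr(r)\ge cdr\min\{r^{1/4},L\}\qquad(1\le r\le D).
\end{equation}
Call $s$ \emph{branching} if there are three vertices at distance $s$ from $o$ and at mutual distances at least $s$. If $s=2r+1$ is branching, then the balls of radius $r$ around these vertices and $o$ are disjoint, so $\Gr(3r+1)\ge4\Gr(r)$. Let $s$ be the first of $3,9,27,\dots$ that is not branching or exceeds $D/100$. Since $\Gr(1)>d$ and $4>3^{5/4}$, we get $\Gr(r)\ge cdr^{5/4}$ for $r\le100s$. This proves \eqref{growth} unless $s$ is finite, non-branching and at most $D/100$.

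In that case take a geodesic $\gamma$ of length $D$ centred at $o$, bi-infinite if $D=\infty$. Every $v$ within distance $D/5$ of $o$ is within distance $s$ of $\gamma$. Otherwise the point of $\gamma$ nearest to $v$ would witness that $s$ is branching. For infinite $G$ this means linear growth, which is excluded.

For finite $G$, the ball of radius $D/5$ is therefore covered by $CD/s$ balls of radius $2s$, and by $C$ balls of radius $D/10$. Iterating the second covering gives $n\le C\Gr(D/10)\le C(D/s)\Gr(2s)$. For $2s\le r\le D$, packing balls along a geodesic gives $\Gr(r)\ge c(r/s)\Gr(2s)\ge crn/D$. This completes \eqref{growth}.

Now let $\gamma_x$ be a uniform geodesic from $x$ to a uniform point of the ball of radius $r$ around $x$, and put
$$w^r_e=\frac1{2rd}\sum_x\pr(e\in\gamma_x).$$
By mass transport, $\sum_{e\ni x}w^r_e\le1/d$. If $\Gr(r)\ge2|S|$, then each $\gamma_x$ with $x\in S$ leaves $S$ with probability at least $1/2$. Hence $w^r(\partial S)\ge|S|/(4rd)$.

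Let $r_j$ be the least radius with $\Gr(r_j)\ge\min\{2^{j+1}d,n\}$. By \eqref{growth}, $2^j/r_j\ge c\min\{2^{j/5},L\}$. Put $w=\sum_{j\ge0}w^{r_j}/(2(j+1)^2)$. If $2^{j-1}d\le|S|\le2^jd$, then
$$w(\partial S)\ge c\min\{2^{j/5},L\}/(j+1)^2 .$$
Since $j\le\ell$ and $L\ge\ell^q/\alpha$, this gives \eqref{iso}. \qed

\subsection{Blocks}
\begin{lemma}\label{blocks}
Let $h_1\le h\le\ell^{60}$. There are an integer $k\le h^{15}$ and an invariant partition of the vertices into blocks $B$, with $|B|\le dh^7$ and $J(\partial B)\le h^{14}$, such that any $k$ vertices in distinct blocks form a set with $\capa\ge h$.
\end{lemma}

\noindent{\bf Proof.}
We shall have $q>62$. So by \eqref{iso}, every finite $T$ with $Cdh^6\le|T|\le n/2$ has $J(\partial T)\ge h$. If $d\le h^8$, take singleton blocks and $k=\lceil Cdh^6\rceil$. If every finite $T$ with $2h\le|T|\le n/2$ has $J(\partial T)\ge h$, take singleton blocks and $k=\lceil2h\rceil$.

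In the remaining case $d>h^8$, and some $S$ with $2h\le|S|\le n/2$ has $J(\partial S)<h$. Sets $T$ of size at most $d/2$ have $J(\partial T)\ge|T|/2$. Hence $d/2<|S|\le Cdh^6$. Put $r=\lceil C'|S|/d\rceil$, where $C'$ is a large universal constant. Call an orbit $O$ of edges, with $d_O$ edges at each vertex, \emph{light} if
$$|\partial S\cap O|>\frac{d_O|S|}{5r}.$$
The light edges at a vertex have total weight at most $5rJ(\partial S)/|S|\le Ch^7/d$. So there are at most $Ch^7\le d/4$ of them. Let the blocks be the components of the graph $G'$ that remains when the light edges are deleted.

We claim that $|B|<2|S|$. If not, then since $G'$ has degree at least $3d/4$, its balls of radius $r$ have volume at least $2|S|$. Define the paths $\gamma_x$ in $G'$ as in Lemma \ref{cond}, and put $u_O=\sum_x\pr(e\in\gamma_x)$ for $e\in O$. Mass transport gives $\sum_Ou_Od_O\le2r$, the sum being over the orbits in $G'$. Counting crossings of $\partial S$, we find
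$$\frac{|S|}2\le\sum_Ou_O|\partial S\cap O|\le\frac{2|S|}5,$$
which is absurd. Therefore $|B|\le Cdh^6$ and $J(\partial B)\le Ch^{13}$.

Finally, let $T$ with $|T|\le n/2$ contain $k$ vertices in distinct blocks. If half of them have at least $d/4$ neighbours outside $T$, then $J(\partial T)\ge k/8$. Otherwise half of them have at least $d/2$ neighbours in $T$ within their own block, so $|T|\ge kd/4$. In both cases $J(\partial T)\ge h$ for $k=\lceil Ch^6\rceil$. \qed

\section{A lower bound on the growth of a cluster}\label{lower}

\subsection{Regions}
In this section $g$ denotes edge weights with $0\le g\le J$ and $\sum_{e\ni x}g_e\le\kappa$. We will take $g=w$ or $g=J$.

A \emph{system of regions} assigns to each vertex $x$ a random finite edge set $R_x$, independently of the percolation. Let $\F_x$ be generated by all the regions and the states of the edges outside $R_x$. Call $x$ a \emph{hole} if
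$$\pr(|\C(x)|\ge N\mid\F_x)<\eta .$$
The system has \emph{parameters $(N,\eta,\delta,M)$ from time $\beta_1$} if the following two conditions hold.
\begin{itemize}
\item At every time $\beta\in[\beta_1,\beta_*]$, each vertex is a hole with probability at most $\delta$.
\item Every edge $e$ satisfies $\kappa\sum_x\pr(e\in R_x)\le M$.
\end{itemize}
We may always decrease $\eta$. In Lemmas \ref{key}--\ref{merge} such a system is given.

\subsection{A key lemma}
Let $F$ be an increasing function of finitely many edges, and let $D_eF\ge0$ be its change when $e$ is opened. Let $\X$ and $\Y$ be disjoint vertex sets determined by the configuration. We call $(F,\X,\Y)$ \emph{compatible} if:
\begin{enumerate}
\item[(1)] $\X\cup\Y$ contains every $N$-large vertex;
\item[(2)] $\one_{x\in\X}$ and $F+\one_{x\in\Y}$ are increasing for every $x$;
\item[(3)] $\pr(x\in\X,\,y\in\Y)\le\E D_{xy}F$ for every edge $xy$.
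\end{enumerate}
Put $a(x)=\pr(x\in\X\mid\F_x)$ and $b(x)=\pr(x\in\Y\mid\F_x)$. By (1), $a(x)+b(x)\ge\eta$ unless $x$ is a hole.

\begin{lemma}\label{key}
Let $(F,\X,\Y)$ be compatible, and let $f$ be a summable function on oriented edges with $0\le f(x,y)\le g_{xy}$. At every time $\beta\ge\beta_1$,
$$\sum_{(x,y)}f(x,y)\,\pr\big(a(x)\ge\tfrac\eta2,\ b(y)\ge\tfrac\eta2\big)\le2\delta\sum_{(x,y)}f(x,y)+\frac{C(1+M)}{\eta^2}\,\frac{d}{d\beta}\E F .$$
\end{lemma}

\noindent{\bf Proof.}
Put $I_e=J_e(1-p_e)\E D_eF$, so that $\frac d{d\beta}\E F=\sum_eI_e$. Fix $(x,y)$ and let $R=R_x\cup R_y$. Primes will denote conditioning on the regions and on the edges outside $R$. Write $a'(z)=\pr'(z\in\X)$ and $b'(z)=\pr'(z\in\Y)$.

By (2) and Harris' inequality, $\Cov'(F+\one_{z\in\Y},\one_{x\in\X})\ge0$ for every $z$. Hence
\begin{equation}\label{harris}
a'(x)b'(z)\le\pr'(x\in\X,z\in\Y)+\Cov'(F,\one_{x\in\X}).
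\end{equation}
Revealing the edges of $R$ one at a time and summing the covariances of the martingale increments gives
$$\Cov'(F,\one_{x\in\X})\le\sum_{e\in R}p_e(1-p_e)\E'D_eF=:I'.$$

Let $t=\pr'(a(x)\ge\eta/2,\ b(y)\ge\eta/2)$. Then $a'(x)\ge\eta t/2$ and $b'(y)\ge\eta t/2$. Outside an event of probability $2\delta$, the conditional probability that $x$ is a hole is at most $1/2$, and so $a'(x)+b'(x)\ge\eta/2$. If then $b'(x)\ge\eta/4$, we have $a'(x)b'(x)\ge\eta^2t/8$. Otherwise $a'(x)\ge\eta/4$, and we have $a'(x)b'(y)\ge\eta^2t/8$. Applying \eqref{harris} with $z=x$ or $z=y$, we get in both cases
$$\eta^2t/8\le\pr'(x\in\X,y\in\Y)+I'.$$
Take expectations and use (3) and $p_e\le\beta_*J_e$. This gives
$$\E t\le2\delta+\frac8{\eta^2}\Big(\E D_{xy}F+\beta_*\sum_e\pr(e\in R_x\cup R_y)I_e\Big).$$
Now multiply by $f(x,y)$ and sum. The lemma follows from $f(x,y)\E D_{xy}F\le e^{2\beta_*}I_{xy}$ and $\sum_{(x,y)}f(x,y)\pr(e\in R_x\cup R_y)\le2M$. \qed

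\subsection{Growth}
\begin{lemma}\label{grow}
Let $\tau\le1$ and $\Phi,N'\ge1$, and put $m=4(N'+N\Phi)/\eta$. Suppose that $m\le n/2$ and $\delta\kappa m\le\Phi/12$. Let $A$ be finite, and condition on the evolution of $\C(A)$ up to time $\beta_1$. Suppose that every finite $S$ containing its current value, with $|S|\le n/2$, has $g(\partial S)\ge\Phi$. Then the conditional probability that $|\C(A)|<N'$ at time $\beta_1+\tau$ is at most
$$\exp\Big(\frac{N'}N-\frac{c\tau^2\eta^2\Phi}{1+M}\Big).$$
\end{lemma}

\noindent{\bf Proof.}
Fix a deterministic set $\Sigma$ that contains the initial value and has $|\Sigma|<N'$. Let $\C^\Sigma(y)$ be the cluster of $y$ in $G\setminus\Sigma$. Under the unconditioned law, put
$$\Delta_\beta(\Sigma)=\sum_{xy\in\partial\Sigma,\ y\notin\Sigma}J_{xy}\,\E_\beta\min\{|\C^\Sigma(y)|,N\},$$
which is increasing in $\beta$. We claim that
\begin{equation}\label{drift}
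\Delta_{\beta_1+\tau/2}(\Sigma)\ge\frac{c\tau\eta^2N\Phi}{1+M}.
\end{equation}

Let $\X=\{y\notin\Sigma:|\C^\Sigma(y)|\ge N\}$. Let $\Y$ consist of $\Sigma$ and all clusters of $G\setminus\Sigma$ of size less than $N$ that are joined to $\Sigma$ by an open edge. Let $F$ be the number of open edges between $\Sigma$ and $\X$.

These are compatible. Condition (1) is clear. For (2), a vertex leaves $\Y$ only when its cluster in $G\setminus\Sigma$ becomes part of $\X$, and then its open edges to $\Sigma$ are added to $F$. For (3), if $x\in\X$ and $y\in\Y$, then $D_{xy}F\ge1$, whether or not $y\in\Sigma$. Moreover,
$$N\,\E F\le\beta_*\Delta_\beta(\Sigma),\qquad\E|\Y\setminus\Sigma|\le\beta_*\Delta_\beta(\Sigma).$$
So \eqref{drift} holds if $\E|\Y\setminus\Sigma|\ge N\Phi$ at some time in $[\beta_1,\beta_1+\tau/2]$. Assume that this never happens, and fix a time in this interval.

The deterministic set $\Omega=\{x:\pr(b(x)\ge\eta/2)>1/2\}$ contains $\Sigma$, and $|\Omega|\le4\E|\Y|/\eta\le m$. By the max-flow min-cut theorem, there are simple paths from $\Sigma$ to $\Omega^c$, stopped on leaving $\Omega$, with total weight $\Phi$ and with weight at most $g_e$ through each edge $e$. Let $f(x,y)$ be the weight of the paths that step from $y$ to $x$. Then $\sum f\le\kappa m$.

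Each path starts at a vertex with $b=1$. With probability at least $1/2$, it ends at a vertex with $b<\eta/2$. Its first such vertex $x$ is a hole or has $a(x)\ge\eta/2$, and the preceding vertex $y$ has $b(y)\ge\eta/2$. So the left side in Lemma \ref{key} is at least $\Phi/2-\delta\kappa m$. That lemma gives
$$\frac{C(1+M)}{\eta^2}\,\frac d{d\beta}\E F\ge\frac\Phi2-3\delta\kappa m\ge\frac\Phi4 .$$
Integrating over the interval proves \eqref{drift}.

Suppose now that the evolution up to time $\beta$ has led to $\C(A)=\Sigma$. This event involves only edges touching $\Sigma$. So each boundary edge $xy$ opens at rate $J_{xy}$, and then adds an unconditioned copy of $\C^\Sigma(y)$. Since $1-e^{-u}\ge\min\{u,1\}/2$, the process
$$\one_{|\C(A)|<N'}\,e^{-|\C(A)|/N}$$
decreases in conditional mean at relative rate at least $\Delta_\beta(\Sigma)/2N$. Apply \eqref{drift} during $[\beta_1+\tau/2,\beta_1+\tau]$, and then Markov's inequality. \qed

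\subsection{Merging}
\begin{lemma}\label{merge}
Let $G$ be finite, $N\ge20$ and $\delta\kappa n\le1$. Suppose that every $S$ with $N/5\le|S|\le n/2$ has
$$g(\partial S)\ge\Phi:=C(1+M)\eta^{-2}(n/N)^7,$$
where $C$ is large enough. Then $\theta(\beta_1+\eps/2)\ge\pr_{\beta_1}(|\C(o)|\ge N)-\eps/2$.
\end{lemma}

\noindent{\bf Proof.}
Use the threshold $\eta'=\eps\eta(N/n)^2/8$ in place of $\eta$. Let $\X=\C(o)$ if $o$ is $N$-large, and $\X=\emptyset$ otherwise. Let $\Y$ be the set of the other $N$-large vertices, and put
$$F=N^{-2}\sum_{\text{clusters }K}|K|^2+\one_{|\C(o)|\ge N}.$$
A vertex leaves $\Y$ only when its cluster merges with $\C(o)$, and this raises $F$ by at least $1$. So the triple is compatible. As $F\le2(n/N)^2$, there is a time in $[\beta_1,\beta_1+\eps/2]$ at which $\frac d{d\beta}\E F\le4(n/N)^2/\eps$. We work at that time.

Let $U_a=\{x:a(x)\ge\eta'/2\}$ and $U_b=\{x:b(x)\ge\eta'/2\}$. Both $\E|\X\setminus U_a|$ and $\E|\Y\setminus U_b|$ are at most $\eta'n/2$. Hence
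$$\pr(\X\ne\emptyset,\Y\ne\emptyset)\le\pr(|U_a|,|U_b|\ge N/2)+2\eta'n/N .$$
On the last event, choose $\lfloor N/4\rfloor$ vertices of $U_b$, and let $S$ be $U_a$ with these removed. Then $g(\partial S)\ge\Phi$, and each boundary edge leads from $U_a$ to $U_b$ or to a hole. By Lemma \ref{key} with $f=g$,
$$\Phi\,\pr(|U_a|,|U_b|\ge N/2)\le3\delta\kappa n+C'(1+M)(\eta')^{-2}(n/N)^2 .$$
By transitivity, the probability that two distinct $N$-large clusters exist is at most $(n/N)\pr(\X\ne\emptyset,\Y\ne\emptyset)$. The last two displays bound this by $\eps/2$ when $C$ is large. Outside that event, all vertices that were $N$-large at time $\beta_1$ lie in one cluster. \qed

\subsection{Constructing regions}
\begin{lemma}\label{regions}
There is a universal constant $b_0$ such that the following holds. Let $h_1\le h\le\ell^{60}$, $dh^{b_0}\le N\le n$ and $\delta\le1/2$. Suppose that at time $\beta_1$, every set with $\capa\ge h$ and at most $h^{b_0}$ vertices contains an $N$-large vertex with probability at least $1-\delta$. Then for $g=w$ and $\kappa=1/d$ there is a system of regions with parameters $(N,h^{-b_0},4\delta,h^{b_0})$ from time $\beta_1$.
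\end{lemma}

\noindent{\bf Proof.}
Take the blocks and the integer $k$ of Lemma \ref{blocks}. The hypothesis and a union bound give $\pr_{\beta_1}(|\C(o)|\ge N)\ge\vartheta:=1/(2k)$. For a union $W$ of blocks containing $o$, define a measure on vertices by
$$\mu_W(z)=\sum_y\pr_{\beta_1}(o\leftrightarrow y\text{ in }W)\,p_{yz}(\beta_1),$$
where $y$ ranges over the neighbours of $z$ in $W$ that lie outside the block of $z$. This measure is increasing in $W$. If $|W|<N$, then an $N$-large cluster must leave $W$, so $\mu_W(W^c)\ge\vartheta$.

Put $\sigma=100k^2$. Start with the block of $o$. Repeatedly add a new block $B$ with $\mu_W(B)\ge\vartheta/\sigma$, stopping when there is none or when $\sigma$ blocks have been added. The final set has $|W|\le(\sigma+1)dh^7<N$. With either reason for stopping,
$$\sum_B\min\{\mu_W(B),\vartheta/\sigma\}\ge\vartheta .$$
So there is a probability measure $\nu\le\mu_W/\vartheta$ that gives each block mass at most $1/\sigma$.

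Fix $\beta\ge\beta_1$, and let $\mathcal L$ be the set of $N$-large vertices. With probability at least $0.99$, $k$ independent samples from $\nu$ lie in distinct blocks. If $\nu(\mathcal L)\le1/(10k)$, they all miss $\mathcal L$ with probability at least $0.9$. The hypothesis therefore gives $\pr(\nu(\mathcal L)\le1/(10k))\le2\delta$. Let $R$ be the set of edges touching $W$, and let $\F$ be generated by the other edges. Outside an event of probability $4\delta$,
$$\E[\nu(\mathcal L)\mid\F]\ge1/(20k).$$

Let $Z$ count the pairs $(y,z)$ as above for which $o\leftrightarrow y$ in $W$, the edge $yz$ is open, and $z\in\mathcal L$. By Harris' inequality, $\E[Z\mid\F]\ge\vartheta\,\E[\nu(\mathcal L)\mid\F]$. Also, $Z$ is at most twice the number of open edges of $R$ that join different blocks. These edges have total weight at most $(\sigma+1)h^{14}$, so $\E[Z^2\mid\F]\le C\sigma^2h^{28}$. Since $Z>0$ implies $o\in\mathcal L$, the second moment method gives
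$$\pr(o\in\mathcal L\mid\F)\ge h^{-b_0}$$
outside the same event, for a universal $b_0$.

Finally, let $(W_x,R_x)$ be uniform among the finitely many images of $(W,R)$ under automorphisms taking $o$ to $x$. Mass transport gives $\sum_x\pr(z\in W_x)=|W|$ for each $z$. Hence $\kappa\sum_x\pr(e\in R_x)\le2|W|/d\le h^{b_0}$. \qed

\section{Proof of Theorems \ref{finite}, \ref{infinite} and \ref{criterion}}\label{proofs}

\noindent{\bf Proof of Theorem \ref{criterion}.}
Put $b_1=240b_0+5$ and $q=36b_1+3$. Let $j_1=\lfloor\ell-4b_1\log_2\ell\rfloor$, with $j_1=\infty$ for infinite graphs, and take $M_0$ so large that $j_1\ge j_0$. Define times by $t_{j_0}=\beta_0$ and $t_{j+1}=t_j+\eps/j^2$. They all lie below $\beta_0+\eps/2$.

We prove two statements by induction on $j\in[j_0,j_1]$, writing $h=j^{60}$ and $N_j=2^jd/h^{b_0}$.
\begin{enumerate}
\item[(A$_j$)] For $g=w$ there is a system of regions with parameters $(N_j,h^{-b_0},4e^{-j^2},h^{b_0})$ from time $t_j$.
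\item[(B$_j$)] Let $A$ be finite, and condition on any evolution for which $|\C(A)|\ge2^jd$ at time $t_j$. Then $|\C(A)|\ge2^{j+1}d$ at time $t_{j+1}$, except with probability $\exp(-\min\{2^{j/8},\ell^3\})$.
\end{enumerate}

Assume (B$_i$) for $j_0\le i<j$, and let $\capa(A)\ge h$. Put $i_0=\max\{j_0,\lfloor\log_2\sqrt h\rfloor\}\le j$. Since $h_0\le h\le\ell^{60}\le\sqrt{n/d}$, assumption \eqref{base} shows that $|\C(A)|\ge2^{i_0}d$ at time $\beta_0$, except with probability $e^{-j^3}$. Now apply (B$_i$) for $i_0\le i<j$. Each step fails with probability at most $e^{-j^3}$, because $2^{i_0/8}\ge j^3$ and $\ell\ge j$.

So $|\C(A)|\ge2^jd$ at time $t_j$, except with probability $e^{-j^2}$. If $|A|\le h^{b_0}$, then $A$ contains an $N_j$-large vertex on this event. Lemma \ref{regions} gives (A$_j$).

For (B$_j$), apply Lemma \ref{grow} with
$$\tau=\eps/j^2,\qquad N'=2^{j+1}d,\qquad\Phi=\min\{2^{j/7},\ell^{2b_1}\}.$$
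The condition on cuts follows from \eqref{iso}. We have $m\le C2^jdh^{b_0}\Phi$. This is at most $n/2$ because $j\le j_1$, and $4e^{-j^2}m/d\le\Phi/12$ because $j_0$ is large. Since $\Phi\ge j^{2b_1}$, the exponent in Lemma \ref{grow} is at most
$$2h^{b_0}-cj^{-4}h^{-3b_0}\Phi\le-\Phi/j^{b_1}\le-\min\{2^{j/8},\ell^3\}.$$
This completes the induction.

The failure probabilities in (B$_j$) sum to at most $\eps/2$. For infinite $G$, taking $A=\{o\}$ proves the theorem. For finite $G$ we obtain
$$\pr_{t_{j_1}}(|\C(o)|\ge N_{j_1})\ge\pr_{\beta_0}(|\C(o)|\ge2^{j_0}d)-\eps/2 .$$
We finish by applying Lemma \ref{merge} to the regions of (A$_{j_1}$). Here $n/N_{j_1}\le\ell^{5b_1}$ and $(1+M)\eta^{-2}\le\ell^{b_1}$, while $\delta\kappa n\le4e^{-j_1^2}2^\ell\le1$. By \eqref{iso}, the relevant cuts have weight at least $c_0\ell^{36b_1+1}$, which suffices when $M_0$ is large. \qed

\medskip
It remains to verify \eqref{base} when the degree is large.

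\begin{prop}\label{large}
Given $\alpha$, $\beta_0>1$ and $\eps\in(0,1)$, there is $H$ such that the following holds. If $G$ is $\alpha$-admissible, $d\ge H$, and $J(\partial S)\ge H$ for all finite $S$ with $d/2\le|S|\le n/2$, then
$$\theta(\beta_0+3\eps)\ge\zeta(\beta_0)-3\eps .$$
\end{prop}

\noindent{\bf Proof.}
Take $\beta_*=\beta_0+3$, choose $\rho>0$ with $\beta_0(1-3\rho)>1$, and put $N=\lfloor\rho d\rfloor$. Consider any time $\beta\ge\beta_0$, and delete any set of at most $N$ vertices. As long as the exploration of a cluster has found fewer than $N$ vertices, each step finds at least a binomial number of new ones, with mean bounded away from $1$ from above. Hence there is $\vartheta>0$ such that, in the remaining graph,
\begin{equation}\label{branch}
\pr(|\C(y)|\ge N)\ge\vartheta,\qquad\pr(s\le|\C(y)|<N)\le Ce^{-cs}.
\end{equation}
Together with \eqref{gw} and $J\ge1/d$, this gives $\pr_{\beta_0}(|\C(o)|\ge N)\ge\zeta(\beta_0)-\eps$ for large $d$.

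\smallskip
\emph{Stars are regions.} Let $R_x$ be the set of edges at $x$, and put $s=\lfloor d^{1/3}\rfloor$ and $k=\lfloor\sqrt d\rfloor$. Sample $k$ independent uniform neighbours of $x$. Explore from each in turn in $G\setminus\{x\}$, avoiding previously found vertices and stopping after $s$ vertices. Since $ks=o(d)$, each exploration finds $s$ vertices with conditional probability at least $\vartheta/2$. So more than $\vartheta k/4$ of the samples are $s$-large, except with probability $e^{-c\sqrt d}$.

If fewer than $\vartheta d/8$ neighbours are $s$-large in $G\setminus\{x\}$, then this count is at most $\vartheta k/4$ with conditional probability at least $1/2$. So that event has probability at most $2e^{-c\sqrt d}$. By \eqref{branch}, all the $s$-large neighbours are $N$-large, except with probability $Cde^{-cs}$. Thus for $g=J$ and $\kappa=2$, the stars form a system of regions from time $\beta_0$, with parameters
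$$(N,\eta,e^{-d^{1/4}},4),\qquad\eta=1-e^{-\vartheta/8}.$$

\smallskip
\emph{Verifying the criterion.} Suppose first that $n/d\ge M_1$, a large constant fixed below. We check \eqref{base} at time $\beta_0+2\eps$. Let $\capa(A)\ge h$ with $h_0\le h\le\sqrt{n/d}$.

If $h\ge4d^2$, then $|A|\ge h/2\ge d\sqrt h$. Otherwise apply Lemma \ref{grow} with $\tau=\eps$, $\Phi=h$ and $N'=d\sqrt h$. Its assumptions hold because $m\le Cdh$. It gives $|\C(A)|\ge d\sqrt h$ at time $\beta_0+\eps$, except with probability $\exp(C\sqrt h-ch)$. Fix $h_0$ so that this is at most $\frac12\exp(-h^{1/20})$ for $h\ge h_0$. Then fix $j_0$ and $M_0$ as in Theorem \ref{criterion}.

Every set of at least $N$ vertices has $\capa\ge\min\{N/2,H\}$. Apply Lemma \ref{grow} from time $\beta_0+\eps$, with $N'=2^{j_0}d$ and with $\Phi$ a constant that is large in terms of $j_0$. This is allowed once $M_1\ge M_0$ and $H$ are large enough. It shows that if $|\C(A)|\ge N$ at time $\beta_0+\eps$, then $|\C(A)|\ge2^{j_0}d$ at time $\beta_0+2\eps$, except with probability $\min\{\eps,\frac12\exp(-4^{j_0})\}$.

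This step is needed for \eqref{base} only when $h<4^{j_0}$, so \eqref{base} follows. Taking $A=\{o\}$, we also get
$$\pr_{\beta_0+2\eps}(|\C(o)|\ge2^{j_0}d)\ge\zeta(\beta_0)-2\eps .$$
Theorem \ref{criterion} now gives the conclusion.

If instead $n/d<M_1$, apply Lemma \ref{merge} directly to the stars. Here $n/N$ is bounded and $2ne^{-d^{1/4}}\le1$. The relevant cuts have weight at least $\min\{N/10,H\}$, which suffices for large $H$. \qed

\medskip
\noindent{\bf Proof of Theorems \ref{finite} and \ref{infinite}.}
Necessity of the cut condition was shown in Section \ref{appl}. For sufficiency, suppose that $\Gamma\to\infty$ and take $J\equiv1/d$. Then $p=\lambda/d$ corresponds to time $\lambda+o(1)$. Proposition \ref{large} and the continuity of $\zeta$ give $\liminf\theta\ge\zeta(\lambda)$ at this time. Combined with \eqref{gw} and Lemma \ref{mean}, this proves Theorem \ref{finite}. Combined with \eqref{gw} and the standard bound $p_c\ge1/d$, it proves Theorem \ref{infinite}(b).

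For Theorem \ref{infinite}(a), take $H$ from Proposition \ref{large} with $\beta_0=2$ and $\eps=1/10$. Put $K=2H/c_0$ and
$$J=1/d+Kw .$$
If $d\ge\max\{H,K\}$, then \eqref{weights} holds, and \eqref{iso} gives $J(\partial S)\ge H$ whenever $|S|\ge d/2$. Hence $\theta(3)\ge\zeta(2)-3/10>0$. At time $3$, every edge is open with probability at most $3(1+K)/d$, so $p_c\le3(1+K)/d$. For smaller $d$ the bound $p_c\le1$ suffices. \qed

\section{Concluding remarks and open problems}\label{conc}

\begin{enumerate}
\item[1.] Some condition like \eqref{diam} is needed. The torus $\mathbb Z_a\times\mathbb Z_b$ with $a=o(\log b)$ has no giant at any fixed $p<1$, because many of its cross-sections are entirely closed. Replacing its vertices by cliques gives examples of large degree. Our exponent $q$ is very large, and the conjecture of \cite{ABS} with its exact hypothesis $\diam=o(n/\log n)$ is not proved here.

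\item[2.] Unimodularity is used in Lemmas \ref{cond}, \ref{blocks} and \ref{regions}, to bound the overlap of randomly placed paths and regions. We have not removed it, so the nonunimodular case of the conjecture of \cite{EH2} is not covered.

\item[3.] Our results locate the threshold to first order and say nothing about the scaling window. It would be interesting to bound $dp_c-1$ in terms of $d$ and $\Gamma$ at the correct order. The product of a clique with $\mathbb Z^2$ suggests that the window itself must depend on more than these two numbers.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Largest random component of a $k$-cube, \emph{Combinatorica} 2 (1982).
\bibitem{ABS} N. Alon, I. Benjamini and A. Stacey, Percolation on finite graphs and isoperimetric inequalities, \emph{Ann. Probab.} 32 (2004).
\bibitem{BFT} I. Benjamini, H. Finucane and R. Tessera, On the scaling limit of finite vertex transitive graphs with large diameter, \emph{Combinatorica} 37 (2017).
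\bibitem{BBCR} B. Bollob\'as, C. Borgs, J. Chayes and O. Riordan, Percolation on dense graph sequences, \emph{Ann. Probab.} 38 (2010).
\bibitem{Ce} R. Cerf, A lower bound on the two-arms exponent for critical percolation on the lattice, \emph{Ann. Probab.} 43 (2015).
\bibitem{CMW} M. Christoph, P. Morawski and Y. Wigderson, The critical probability for percolation on finite graphs, arXiv:2608.19145.
\bibitem{CS} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993).
\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and V. Tassion, Supercritical sharpness of percolation, preprint (2026).
\bibitem{DEKK} S. Diskin, J. Erde, M. Kang and M. Krivelevich, Percolation on high-dimensional product graphs, preprint (2022).
\bibitem{DGRSY} H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin, Existence of phase transition for percolation using the Gaussian free field, \emph{Duke Math. J.} 169 (2020).
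\bibitem{DT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{E} P. Easo, Sharpness and locality for percolation on finite transitive graphs, preprint (2024).
\bibitem{EH1} P. Easo and T. Hutchcroft, Supercritical percolation on finite transitive graphs I: Uniqueness of the giant component, arXiv:2112.12778.
\bibitem{EH2} P. Easo and T. Hutchcroft, The critical percolation probability is local, arXiv:2310.10983.
\bibitem{ER} P. Erd\H os and A. R\'enyi, On the evolution of random graphs, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 5 (1960).
\bibitem{FKM} A. Frieze, M. Krivelevich and R. Martin, The emergence of a giant component in random subgraphs of pseudo-random graphs, \emph{Random Structures Algorithms} 24 (2004).
\bibitem{HT} T. Hutchcroft and M. Tointon, Non-triviality of the phase transition for percolation on finite transitive graphs, preprint (2021).
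\bibitem{Ke} H. Kesten, Asymptotics in high dimensions for percolation, in \emph{Disorder in Physical Systems}, Oxford Univ. Press, 1990.
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge Univ. Press, 2016.
\bibitem{N} A. Nachmias, Mean-field conditions for percolation on finite graphs, \emph{Geom. Funct. Anal.} 19 (2009); arXiv:0709.1719.
\bibitem{OAI} OpenAI, No percolation at criticality on quasi-transitive graphs, preprint (2026), github.com/openai/math.
\bibitem{PS} C. Panagiotis and F. Severo, Gap at 1 for the percolation threshold of Cayley graphs, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{Pe} M. Penrose, On the spread-out limit for bond and continuum percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{Sch} R. Schonmann, Stability of infinite clusters in supercritical percolation, \emph{Probab. Theory Related Fields} 113 (1999).
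\bibitem{ST} P. Spanos and M. Tointon, Spread-out percolation on transitive graphs of polynomial growth, preprint (2024).
\end{thebibliography}

\end{document}
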